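\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}
\newcommand{\e}{\epsilon}
\newcommand{\qs}{\textbf{qs}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\reg}{reg}
\title{Optimal packings of Hamilton cycles\\ in sparse pseudo-random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A Hamilton cycle of type $\ell$ in a $k$-uniform hypergraph $H$ consists of every $\ell$th interval of length $k$ in a cyclic order of the $n$ vertices. Bal and Frieze packed such cycles into $(\e,p)$-regular hypergraphs so as to miss an $\e^\alpha$-fraction of the edges. We show that, for a small constant $\e$ and every $p>0$, these hypergraphs contain the largest conceivable number $\lfloor \ell|H|/n\rfloor$ of edge-disjoint cycles, provided that $\ell\nmid k$ or $H$ is vertex-regular. In the remaining case we find the maximum asymptotically. The proof works for all $1\le\ell\le k$, and under a weaker pseudo-randomness condition it works for $p\gg(\log n/n)^{1/3}$.
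\end{abstract}

\section{Introduction}

Frieze and Krivelevich \cite{FK}, Frieze, Krivelevich and Loh \cite{FKL}, and Bal and Frieze \cite{BF} showed that most edges of a pseudo-random $k$-uniform hypergraph ($k$-graph) can be covered by edge-disjoint Hamilton cycles, even when its density is a negative power of $n$. We obtain exact decompositions in this sparse setting.

Let $H$ be a $k$-graph on a set $V$ of $n$ vertices, identified with its edge set, and let $\ell\le k$ divide $n$. A Hamilton cycle of \emph{type} $\ell$ consists of the $n/\ell$ intervals of length $k$ that start at multiples of $\ell$ in some cyclic order of $V$. Cycles of type 1 are \emph{tight}, and those of type $k$ are perfect matchings. Write $\nu_\ell(H)$ for the largest number of edge-disjoint type $\ell$ Hamilton cycles in $H$. Clearly $\nu_\ell(H)\le\lfloor\ell|H|/n\rfloor$. If $\ell\mid k$, each cycle has all degrees equal to $k/\ell$. So in that case also $\nu_\ell(H)\le\ell\reg(H)/k$, where $\reg(H)$ is the largest degree of a vertex-regular spanning subgraph.

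For $\ell<k/2$ put $z=\lceil(k-\ell)/\ell\rceil\ge2$ and $q=\ell z>k/2$. In \cite{BF}, $H$ is called \emph{$(\e,p)$-regular} if, for $1\le d\le\ell$ and $1\le s\le2z+2$, any $s$ distinct $(k-d)$-sets spanning at most $k+2q$ vertices are simultaneously completed to edges by $(1\pm\e)n^dp^s/d!$ sets of size $d$. The main theorem there says that if $2q\mid n$ and $\e^{16z+12}np^{8z}\gg\log^{8z+5}n$, then some packing misses at most an $\e^{1/(9+7z^3)}$-fraction of the edges. (Here $a\gg b$ means $a/b\to\infty$.)

Approximate packings have since been found in random hypergraphs for loose cycles \cite{FLMN}, and in wide classes of dense hypergraphs \cite{FKS,EJ,JKS}. Exact results are very recent. Lang, Piga and Sanhueza-Matamala \cite{LPS} decomposed large complete $k$-graphs into Hamilton cycles of each type, and they report similar independent work of Keevash and Staden. Fan and Lu \cite{FL} found tight Hamilton decompositions when the minimum codegree is at least $(1-\e)n$. Cheng, Glock and Lane \cite{CGL} found decompositions into perfect matchings when it is at least $(1/2+o(1))n$. The theorems of \cite{LPS,FL,CGL} all require density above $1/2$.

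We use the following notion of pseudo-randomness. For a $(k-1)$-set $A$ let $N(A)=\{v:A\cup\{v\}\in H\}$.

\begin{defn}\label{typ}
$H$ is \emph{$(\e,p)$-typical} if $|N(A_1)\cap\dots\cap N(A_s)|=(1\pm\e)np^s$ for all distinct $(k-1)$-sets $A_1,\dots,A_s$ such that either $s\in\{1,2\}$, or $s=3$ and $|A_1\cup A_2\cup A_3|=k$.
\end{defn}

\begin{thm}\label{main}
For every $k\ge3$ there are $\e_0,C>0$ such that the following holds. Let $1\le\ell\le k$, let $n$ be a sufficiently large multiple of $\ell$, and let $\e\le\e_0$ and $np^3\gg\log n$. Let $H$ be an $(\e,p)$-typical $k$-graph on $n$ vertices.
\begin{enumerate}
\item[(a)] If $\ell\nmid k$, or if $H$ is vertex-regular, then $\nu_\ell(H)=\lfloor\ell|H|/n\rfloor$.
\item[(b)] If $\ell\mid k$, then $\nu_\ell(H)=(1-o(1))\ell\reg(H)/k$, and a largest packing misses at most a $C(\e+n^{-1/3})$-fraction of the edges.
\end{enumerate}
\end{thm}

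In particular, $H$ decomposes into type $\ell$ Hamilton cycles if and only if $n/\ell$ divides $|H|$ and, when $\ell\mid k$, $H$ is vertex-regular.

An $(\e,p)$-regular $k$-graph with $p>0$ is $(\e,p)$-typical. Its count for $d=1$, $s=6$ is a positive integer, so $np^6\ge1/2$ and $np^3\ge\sqrt{n/2}$. Thus \emph{Theorem \ref{main} applies to the hypergraphs of \cite{BF} with no condition on $p$}. In the range treated in \cite{BF} one has $\e\ge n^{-1/3}$, so the loss in (b) is $O(\e)$. In Section \ref{limits} we show that this order is best possible, and that for $k=3$ part (a) is false without the case $s=3$ of Definition \ref{typ}. We do not determine $\nu_\ell(H)$ exactly in (b).

We deduce Theorem \ref{main} from a statement about tight cycles in which only part of $H$ need be pseudo-random.

\begin{thm}\label{tight}
For every $k\ge3$ there is $\e>0$ such that the following holds for every constant $K$, when $np^3\gg\log n$ and $n$ is sufficiently large. Let $H$ be a $k$-graph on $n$ vertices in which every vertex has degree $kr$, with $r$ an integer, and every $(k-1)$-set lies in at most $Knp$ edges. If $H$ has an $(\e,p)$-typical spanning subgraph $H_0$, then $H$ decomposes into $r$ tight Hamilton cycles.
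\end{thm}

\section{Proof overview and organization}

The main idea is to fix the order in which each edge will be traversed before looking for any cycle. Until Section \ref{finish}, $\e$ is a small constant that depends only on $k$.

\begin{defn}
A \emph{tuple} is a sequence of $k-1$ distinct vertices, and an \emph{arc} is a sequence of $k$ distinct vertices. The arc $v_1\dots v_k$ leaves the tuple $v_1\dots v_{k-1}$ and enters the tuple $v_2\dots v_k$. An \emph{oriented $k$-graph} is a set of arcs with distinct underlying sets. It is \emph{balanced} if every tuple $x$ has equal out-degree $d^+(x)$ and in-degree $d^-(x)$. It is \emph{$r$-balanced} if, in addition, every vertex is the last entry of exactly $r$ arcs.
\end{defn}

In a balanced oriented $k$-graph each vertex occurs equally often in all $k$ positions. So a balanced orientation of the $k$-graph in Theorem \ref{tight} is $r$-balanced. A \emph{walk} is a sequence of vertices in which any $k$ consecutive terms form an arc. A \emph{path} is a walk without repeated vertices. Its \emph{ends} are its first and last tuples, and its other vertices form its \emph{interior}. A Hamilton cycle in an oriented $k$-graph is a closed walk that visits each vertex once. It is tight and 1-balanced. Tuples are \emph{disjoint} if they share no vertex.

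For a tuple $x$ and $i\in[k]$, let $N_i(x)$ be the set of vertices whose insertion into $x$ as the $i$th entry gives an arc.

\begin{defn}
An oriented $k$-graph on $V$ is \emph{$p$-good into} $W\subseteq V$ if $np^2=\Omega(n^{1/4})$ and
\[|N_i(x)\cap W|=(1\pm(\e+o(1)))p|W|,\qquad |N_i(x)\cap N_j(y)\cap W|=(1\pm(\e+o(1)))p^2|W|\]
for all $i,j$ and all tuples $x,y$ with different underlying sets. It is \emph{$p$-good} if this holds for $W=V$.
\end{defn}

Note that then $np=\Omega(n^{5/8})$. As in \cite{BF}, an event holds \qs\ (quite surely) if it fails with probability $n^{-\omega(1)}$. Theorem \ref{tight} follows from three lemmas. The first finds a balanced orientation, the second finds an absorber, and the third covers almost everything else.

\begin{lemma}\label{orient}
Let $H$ be as in Theorem \ref{tight}. Order each edge uniformly at random and mark it with probability $1/4$, all independently. Then \qs\ we can reorder some marked edges so that the orientation becomes balanced.
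\end{lemma}

\begin{lemma}\label{absorb}
There is $\rho=\rho(k)>0$ such that the following holds. Let $G$ be $p$-good and let $0\le s\le\rho n^{k-1}p$ be an integer. Then there are an integer $r_0$ and an $(r_0-s)$-balanced $A\subseteq G$ with this property: if $X$ is $s$-balanced, is edge-disjoint from $A$ and has out-degrees at most $\rho np$, then $A\cup X$ decomposes into $r_0$ Hamilton cycles.
\end{lemma}

\begin{lemma}\label{approx}
Let $\gamma,K>0$ be constants and let $np^3\ge1$. Let $D$ and $G$ be edge-disjoint oriented $k$-graphs on $V$, where $G$ is $p$-good. Suppose that in $D$ every tuple satisfies $np/K\le d^+(x)=(1+o(1))d^-(x)\le Knp$, and every vertex is the last entry of $(1+o(1))r$ arcs, with $r$ an integer. Then $D\cup G$ contains $r$ edge-disjoint Hamilton cycles that cover all but $\gamma np$ of the arcs of $D$ leaving each tuple.
\end{lemma}

These are proved in Sections \ref{s:orient}, \ref{s:absorb} and \ref{s:approx}. Section \ref{finish} derives the theorems.

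Several ingredients come from earlier work. Our slots are the absorbers of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, and we use the distributive absorption of Montgomery \cite{M}. Cancelling unmatched path ends by local gadgets appears, for dense hypergraphs, in \cite{PS,LoPS}. Breaking a leftover into short cycles with reserved ones is in the spirit of \cite{BKLO}. Lemma \ref{approx} follows the plan of Joos, K\"uhn and Sch\"ulke \cite{JKS}, and random walk weights are also used in \cite{W}. Tight cycles are split into cycles of other types in \cite{LPS,FL}, and \cite{FL} also exchanges consecutive vertices, for a different purpose.

\subsection{Concentration bounds and other tools}

We use the inequalities of Chernoff and McDiarmid freely. Suppose $G$ is $p$-good into $n^{O(1)}$ given sets of linear size. Then \qs\ a random subgraph of constant density $\gamma$ is $\gamma p$-good into these sets, and into a random subset of constant density of each. When a proof has boundedly many embedding steps, we split $G$ at random beforehand and give each step its own part. Different steps then use different edges.

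The first fact is the matching theorem of Ehard, Glock and Joos \cite{EGJ}, in the weighted form of \cite[Section 3.4]{JKS}. The second is from \cite{M}. The third is a case of the matrix Bernstein inequality \cite{T}.

\begin{fact}\label{nibble}
Let a hypergraph of fixed uniformity have $n^{O(1)}$ edges, with weights in $[n^{-O(1)},1]$. Suppose the total weight is at most $1$ at each vertex and at most $n^{-1/2}$ at each pair of vertices. Given $n^{O(1)}$ edge sets, each of weight at least $n^{1/2}$, there is a matching whose number of edges in each set is $1+o(1)$ times the weight of that set.
\end{fact}

\begin{fact}\label{template}
For large $m$ there is a bipartite graph of maximum degree at most $100$, with classes $I$ and $Y\cup Z$, where $|I|=3m$ and $|Y|=|Z|=2m$, such that $I$ has a perfect matching to $Y\cup Z'$ for every $m$-set $Z'\subseteq Z$.
\end{fact}

\begin{fact}\label{matrix}
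Let a random graph on $n^{O(1)}$ vertices have independent edges and expected degrees at most $\Delta$, where $\Delta\ge\log^3n$. Then \qs\ its adjacency matrix is within $\sqrt\Delta\log n$ of its mean in operator norm.
\end{fact}

Nearly all our choices are made by the following random greedy argument.

\begin{lemma}\label{select}
Consider $n^{O(1)}$ \emph{tasks}. Each task $\tau$ has a random outcome that uses a set $S_\tau$ of $O(1)$ \emph{tokens}, and any given token lies in $S_\tau$ with probability $o(1/\log n)$. Suppose that, for independent outcomes,
\begin{equation}\label{conflict}
\sum_{\sigma\ne\tau}\Pr[S_\sigma\cap S_\tau\ne\emptyset]\le1/20\qquad\text{for every }\tau.
\end{equation}
Let $n^{O(1)}$ \emph{test functions} be given, each assigning a value in $[0,1]$ to every outcome of every task. Then we can choose one outcome for each task so that no token is used twice and each test function has total at most $4\mu+\log^2n$, where $\mu$ is its expected total.
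\end{lemma}

\begin{proof}
Treat the tasks in turn. Sample each outcome conditioned on avoiding the tokens already used, and halt if this event has probability below $1/2$. For a function $\phi$ with values in $[0,1]$, each step has $\E[e^\phi\mid\text{past}]\le1+2(e-1)\E\phi\le e^{4\E\phi}$, where $\E\phi$ refers to the unconditioned outcome. So the total exceeds $4\mu+t$ with probability at most $e^{-t}$. This deals with the test functions.

Now fix $\tau$. For an outcome $S$ of another task let $\phi(S)=\Pr[S_\tau\cap S\ne\emptyset]$, so that $\phi\le\delta$ for some $\delta=o(1/\log n)$. Apply the bound to $\phi/\delta$ with $t=1/(4\delta)$. Then \qs\ the total of $\phi$ is at most $1/5+1/4$, and we do not halt at $\tau$.
\end{proof}

The \emph{load} of a token is the expected number of tasks that use it. Condition \eqref{conflict} holds if all loads are below a small enough constant.

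\subsection{Properties of good oriented $k$-graphs}

Throughout this subsection $G$ is $p$-good.

\begin{lemma}\label{walks}
Let $G$ be $p$-good into $W$, where $m=|W|=\Omega(n)$, and let $3(k-1)\le j\le9k$. For any tuples $x,y$ there are $(1\pm O_k(\e))m^jp^{j+k-1}$ walks $xw_1\dots w_jy$ with all $w_i\in W$.
\end{lemma}

\begin{proof}
By choosing the first few $w_i$ one at a time, we may assume $j=3(k-1)$. Put $M(a,b)=(pm)^{1-k}$ if $b\in W^{k-1}$ and $ab$ is a walk, and $M(a,b)=0$ otherwise. For each tuple $a$ the row sum is $1\pm O(\e)$.

If $a,a'$ share $s$ vertices, then
\[\sum_bM(a,b)M(a',b)\le(1+O(\e))m^{1-k}p^{-s}.\]
Indeed, as we choose the entries of $b$, the two tuples being extended have the same underlying set in at most $s$ steps. For fixed $a$ and $s\ge1$, the tuples $a'$ sharing $s$ vertices with $a$ have total weight $O((pm)^{-s})$ under $M(x,\cdot)$. Since $p^2m\to\infty$, the vector $\alpha=M^2(x,\cdot)$ on $W^{k-1}$ has sum $1\pm O(\e)$ and $\|\alpha\|_2^2\le(1+O(\e))m^{1-k}$. Hence $\|\alpha-m^{1-k}\mathbf 1\|_2^2=O(\e)m^{1-k}$.

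The same holds for the vector $\beta$ obtained by walking backwards from $y$. By Cauchy--Schwarz, $\langle\alpha,\beta\rangle=(1\pm O(\e))m^{1-k}$. The number of walks is $(pm)^{4(k-1)}\langle\alpha,\beta\rangle$.
\end{proof}

A \emph{connector} between disjoint tuples is a path from one to the other with $9k$ interior vertices, which we call its \emph{new} vertices. A \emph{slot} for $v$ is a pair of paths
\[x_1\dots x_{2k-2}\quad\text{and}\quad x_1\dots x_{k-1}\,v\,x_k\dots x_{2k-2},\]
called \emph{short} and \emph{long}. Its new vertices are the $x_i$. The two paths are edge-disjoint and have the same ends.

\begin{lemma}\label{embed}
For $\omega>0$ there is $C=C(k,\omega)$ such that the following holds for every constant $0<\theta\le1/C$. Consider requests, each for a connector with prescribed ends or for a slot for a prescribed vertex. Each request has at most $100$ \emph{colours}, and a set $W$ of size at least $\omega n$ into which $G$ is $p$-good. Suppose each colour belongs to at most $n/C$ requests, each tuple is prescribed at most $\theta np$ times, and each vertex is prescribed for at most $\theta n^{k-1}p$ slots.

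Then the requests can be met edge-disjointly, with new vertices in the given sets, so that requests sharing a colour share no new vertex, and each tuple occurs on at most $C\theta np$ of the paths.
\end{lemma}

\begin{proof}
Implied constants depend on $k$ and $\omega$. We apply Lemma \ref{select} with one task per request. Its tokens are the arcs it uses and the pairs (new vertex, colour of the request).

For a connector from $x$ to $y$, take a uniformly random walk among those counted in Lemma \ref{walks} with $j=9k$. Cut the interior into three equal intervals. If one interval is omitted, Lemma \ref{walks} shows that the law of the rest is at most a constant times that of independent random walks in $W$, run forwards from $x$ and backwards from $y$. Every arc, and every pair of positions, misses one of the intervals. A step of such a walk picks a given vertex with probability $O(1/(np))$. So each token has probability $O(1/(np))$, and we obtain a path with probability $1-o(1)$. We condition on this. There are $O((np)^{i-1})$ walks of $i$ arcs ending in a given arc, and each is followed from its first tuple with probability $O((np)^{-i})$. The same holds backwards. Hence connectors put load $O(\theta)$ on each arc.

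For a slot for $v$, choose uniformly among those with new vertices in $W$. Given any one arc of the long path, the remaining $x_i$ can be chosen moving outwards, in $\Theta(np^2)$ ways each. So that arc is within a constant factor of uniform on $\Theta(n^{k-1}p)$ arcs containing $v$, and a given vertex is new with probability $O(1/n)$. An arc of the short path determines two arcs of the long path. Hence a given arc lies on the short path with probability $O(n^{-k}p^{-3})$, and this is possible for only $O(np^2)$ vertices $v$. So slots also put load $O(\theta)$ on each arc.

It remains to bound the probability that two requests share a new vertex. This is $O(1/n)$ if one of them is a slot. For two connectors, compare one random walk step of each. They pick the same vertex with probability $O(1/n)$ if the tuples being extended have different underlying sets, and $O(1/(np))$ otherwise. Unless both are first steps, the second case has probability $O(1/(np))$, and $(np)^{-2}=o(1/n)$. For two first steps, it arises for only $O(\theta np)$ other requests. Thus the sum in \eqref{conflict} is $O(1/C+\theta)$. The last assertion follows from one test function per tuple, using the bound on the loads of arcs.
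\end{proof}

A \emph{piece} is an ordered pair of tuples, thought of as the ends of a path to be supplied later. To \emph{join} a list of disjoint pieces is to find, for some cyclic order of the list, paths from the second tuple of each piece to the first tuple of the next. Their interiors must be disjoint from each other and from the pieces.

\begin{lemma}\label{join}
For $\omega>0$ there is $\theta>0$ such that the following holds. Let each of $n^{O(1)}$ colours have a list of pieces, a set of \emph{loose} vertices, and two sets $W_1,W_2$ of size at least $\omega n$ into which $G$ is $p$-good. Within a colour these objects are pairwise disjoint, and some piece consists of two disjoint tuples. Suppose each colour has at most $\theta n$ pieces and loose vertices, each tuple is in at most $\theta np$ pieces, and each vertex is loose at most $\theta n^{k-1}p$ times.

Then all lists can be joined by edge-disjoint paths whose interiors, in each colour, consist of all the loose vertices and some vertices of $W_1\cup W_2$.
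\end{lemma}

\begin{proof}
By Lemma \ref{embed}, find a slot in $W_1$ for each loose vertex, and regard its long path as a further piece. Apply the lemma again to find connectors in $W_2$ between consecutive pieces.
\end{proof}

Given $W\subseteq V$, a \emph{$W$-flexible path} is a subgraph together with disjoint tuples $x,y$ outside $W$, called its ends, such that for every $S\subseteq W$ the subgraph contains a path from $x$ to $y$ with vertex set $V\setminus S$.

\begin{lemma}\label{flex}
There are $\eta,\theta_0>0$, depending only on $k$, such that the following holds. Form disjoint sets $W_1,W_2$ by placing each vertex independently in each with probability $\eta$. Then \qs\ $G$ contains $\lfloor\theta_0n^{k-1}p\rfloor$ edge-disjoint $(W_1\cup W_2)$-flexible paths, no two of which have a common end.
\end{lemma}

\begin{proof}
Choose $\eta,\sigma,\theta_0$ in this order, each small in terms of those before it, with $L=1/\sigma$ an integer. We take $\e$ small in terms of $\sigma$. Extend $W_1,W_2$ to a random partition of $V$ into $W_1,\dots,W_4$, of density $\eta$ each, and $Y_1,Y_2,Y_3$, of equal densities. Put $F=W_1\cup\dots\cup W_4$. Take one colour $c$ for each required path, and give it disjoint tuples $x_c,y_c$ in $Y_3$, using no tuple twice.

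By Lemma \ref{embed}, find in each colour a slot in $Y_1$ for every $v\in F$. By the same lemma, string the short paths of each colour together into one \emph{chain}, using connectors in $Y_2$.

Next, in each colour, we cover all but $\sigma n$ of the unused vertices of $V\setminus F$ by disjoint paths on $L$ vertices. We do so greedily, never using an arc twice and never using as an end a tuple that has already been an end $\sqrt{\theta_0}\,np$ times. To see that this is possible, let $|S|\ge\sigma n$. Each vertex lies in $N_k(x)$ for $(1\pm O(\e))n^{k-1}p$ tuples $x$, and each pair does so for $(1\pm O(\e))n^{k-1}p^2$ tuples. By Chebyshev's inequality, all but an $O(\e)$-fraction of tuples have $|N_k(x)\cap S|\ge\sigma np/2$. Run a random walk on $L$ vertices from a uniform tuple. Each of its tuples and arcs has at most twice the uniform law. If $\pi_j$ is the probability that its first $j$ vertices lie in $S$, then $\pi_{j+1}\ge(\pi_j-O(\e))\sigma/3$, so $\pi_L\ge(\sigma/4)^L$. The probability of a repeated vertex, a used arc or a forbidden end is $O(L\sqrt{\theta_0})$, which is smaller. So $S$ contains a suitable path.

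Now apply Lemma \ref{join} with the sets $W_3,W_4$. The pieces of colour $c$ are its chain, its paths on $L$ vertices, and $(y_c,x_c)$. The uncovered vertices of $V\setminus F$ are loose. This gives a path from $x_c$ to $y_c$ that contains $V\setminus F$ and avoids $W_1\cup W_2$. Any missing vertices of $F$ can be inserted by switching their slots to the long paths.
\end{proof}

\begin{lemma}\label{close}
There is $\beta=\beta(k)>0$ such that for every $b$ there is $\theta>0$ for which the following holds. Let $V$ be partitioned into $b$ parts of size $(1+o(1))n/b$, with $G$ being $p$-good into each. Let each of at most $\theta n^{k-1}p$ colours $c$ have a set $U_c$ that meets at most $\beta b$ parts, and a list of disjoint pieces inside $U_c$. Suppose each tuple is in at most $\theta np$ pieces.

Then all lists can be joined by edge-disjoint paths whose interiors in colour $c$ partition $V\setminus U_c$. For an empty list we obtain a tight cycle on $V\setminus U_c$.
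\end{lemma}

\begin{proof}
Keep half of $G$ for Lemma \ref{join}. Share the other half among the unions $O$ of at most $\beta b$ parts, and apply Lemma \ref{flex} on $V\setminus O$ for each $O$. Give colour $c$ a set $O\supseteq U_c$, and add one of the corresponding flexible paths to its list. Apply Lemma \ref{join} with $\omega=\eta/2$, the vertices of $O\setminus U_c$ being loose. Finally, let the flexible path cover what remains of $V\setminus O$.
\end{proof}

\section{Proof of Lemma \ref{orient}}\label{s:orient}

Implied constants may depend on $K$. Write $[x]$ for the unit vector of a tuple $x$, and put $\partial(v_1\dots v_k)=[v_2\dots v_k]-[v_1\dots v_{k-1}]$. Let $\xi$ be the sum of $\partial e$ over all current arcs $e$. Our aim is $\xi=0$. Let $a_i(v)$ be the number of arcs with $v$ in position $i$, and let $B=\sqrt{np}\log n$. Note that $r=\Theta(n^{k-1}p)$. Initially, \qs, $\|\xi\|_\infty\le B$ and $a_i(v)=r\pm\sqrt r\log n$.

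There are three steps. We share the marked arcs of $H_0$ at random among them, and call an arc \emph{available} in the step that owns it. The following holds \qs. Given $s$ tuples whose underlying sets are as in Definition \ref{typ}, and a place in each for an extra vertex, there are $\Theta(np^s)$ vertices that turn all of them into available arcs.

Each step applies Lemma \ref{select}, the tokens being the arcs to be reordered. Within a task, each random vertex is chosen to be different from all earlier vertices of the task. Each token will have probability $O(1/(np^3))=o(1/\log n)$, and we shall check that its load is $O(B/(np))$. By test functions, each $(k-1)$-set then lies in $O(B)$ reordered arcs, so that $\|\xi\|_\infty=O(B)$ throughout.

\medskip\noindent\textbf{Step 1: making $a_i(v)=r$.}
For each $i<k$, pair the units of surplus in $a_i$ with the units of deficit. For a pair with surplus at $u$ and deficit at $v$, choose a random vertex $w$. Choose a random available arc with $u,w$ in positions $i,k$, and one with $w,v$ in positions $i,k$. Exchange these two entries in both arcs. This moves a unit of $a_i$ from $u$ to $v$, and changes no other $a_j$ with $j<k$. A given arc can be used by $O(\sqrt r\log n)$ tasks, each time with probability $O(1/r)$, so the loads are as claimed. Since $\sum_ia_i(v)=kr$, we end with $a_i(v)=r$ for all $i$ and $v$. Consequently
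\begin{equation}\label{marg}
\sum_{x:\,x_d=v}\xi(x)=a_{d+1}(v)-a_d(v)=0\qquad(d\in[k-1],\ v\in V).
\end{equation}

\medskip\noindent\textbf{Step 2: moving the error to the first position.}
A \emph{$d$-dipole} is a vector $[y]-[y^*]$, where the tuples $y,y^*$ differ only in position $d$. Write $\xi$ as a sum of terms $[x]-[x']$, with each tuple in $O(B)$ terms. Each term is a task. Choose a random tuple disjoint from $x$ and $x'$. Passing from $x$ to this tuple and on to $x'$, one entry at a time, expresses the term as a sum of $2(k-1)$ dipoles. Over all tasks, any given dipole occurs $O(B/n)$ times in expectation. Indeed, if $j$ of its $k$ vertices are to come from the random tuple, then $O(Bn^{j-1})$ tasks can produce it, each with probability $O(n^{-j})$.

Consider a $d$-dipole $[y]-[y^*]$ of the task with $d\ge2$, and let $u=y_d$ and $w=y_d^*$. For vertices $t_1,\dots,t_{d-1}$, let $e_m$ and $e_m^*$ be the $m$th intervals of length $k$ in $yt_1\dots t_{d-1}$ and $y^*t_1\dots t_{d-1}$. Obtain $\hat e_m$ and $\hat e_m^*$ from them by moving $u$ and $w$, respectively, to the front. Choose $t_1,\dots,t_{d-1}$ in turn, with $t_m$ uniform among the $\Theta(np^2)$ vertices that make $\hat e_m$ and $e_m^*$ available. Reorder these arcs to $e_m$ and $\hat e_m^*$. The change in $\xi$ is
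\[\sum_{m<d}(\partial e_m-\partial e_m^*)-\sum_{m<d}(\partial\hat e_m-\partial\hat e_m^*).\]
The first sum telescopes to $[y^*]-[y]$ plus a 1-dipole. Each term of the second sum is a 1-dipole. So after this step $\xi$ is a sum of 1-dipoles.

Given an arc in the role of $\hat e_m$ or $e_m^*$, there are $O(np)$ choices for the missing one of $u,w$. There are then $O(np^2)$ choices for each of $y_{m-1},\dots,y_1$. Its load is therefore
\[O\big((B/n)\cdot np\cdot(np^2)^{m-1}\cdot(np^2)^{-m}\big)=O(B/(np)).\]
Treating the dipole changes $(a_i(u))_i$ by a vector that depends only on $d$, and changes $(a_i(w))_i$ by the opposite vector. By \eqref{marg}, each vertex plays the roles of $u$ and $w$ equally often among the $d$-dipoles. So the $a_i(v)$ are unchanged, and \eqref{marg} still holds.

\medskip\noindent\textbf{Step 3: cancelling the 1-dipoles.}
Here $g,g',g''$ denote sequences of $k-2$ distinct vertices. We have $\sum_u\xi(ug)=0$ for each $g$. So $\xi$ is a sum of dipoles $[ug]-[vg]$ in which each tuple occurs $O(B)$ times. By \eqref{marg}, the corresponding pairs $u\to v$ form an Eulerian multidigraph on $V$, with degrees $O(Bn^{k-2})$.

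Split this multidigraph into cycles. Triangulate each cycle of length at least three in zigzag fashion, so that each of its vertices is in at most three triangles. For each triangle $uvw$, oriented like its cycle, add the three dipoles
\[([vg]-[ug])+([wg]-[vg])+([ug]-[wg])=0.\]
As each vertex is in $O(Bn^{k-2})$ triangles, we can choose the sequences $g$ greedily so that each tuple still occurs $O(B)$ times. Now $u\to v$ and $v\to u$ occur equally often for all $u,v$. Thus $\xi$ is a sum of terms
\[[ug]-[vg]-[ug']+[vg'],\]
with each tuple in $O(B)$ terms. Each term is a task.

Choose a random tuple $wg''$ disjoint from the vertices of the term. The term equals $S(u,g)-S(v,g)-S(u,g')+S(v,g')$, where $S(u,g)=[ug]-[wg]-[ug'']+[wg'']$. If $h$ is obtained from $g$ by deleting one entry $a$, define
\[T(u,w,g,h)=[ug]-[wg]-[wuh]+[uwh].\]
Replacing the entry $a$ of $g$ leaves $h$ unchanged. So by changing $g$ into $g''$ one entry at a time, we write $S(u,g)$ as a signed sum of $2(k-2)$ vectors $T$. As in Step 2, any given $T$ occurs $O(B/n)$ times in expectation.

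For a further vertex $t$, the three reorderings
\[uhta\mapsto ugt,\qquad wgt\mapsto whta,\qquad wuht\mapsto uwht\]
change $\xi$ by $-T(u,w,g,h)$, because
\begin{gather*}
\partial(ugt)-\partial(wgt)=[wg]-[ug],\qquad \partial(whta)-\partial(uhta)=[uht]-[wht],\\
\partial(uwht)-\partial(wuht)=[wht]-[uht]+[wuh]-[uwh].
\end{gather*}
The reverse reorderings change $\xi$ by $+T$. The sets underlying $ug$, $wg$ and $uwh$ lie in one $k$-set. So, for either sign, $\Theta(np^3)$ vertices $t$ make the three arcs available, and we choose one uniformly. Given one of the three arcs, the one missing vertex has $O(np^2)$ choices. The load is therefore $O((B/n)\cdot np^2/(np^3))=O(B/(np))$. Cancelling every $T$ in this way gives $\xi=0$. \qed

\section{Proof of Lemma \ref{absorb}}\label{s:absorb}

We first use reserved paths to cut $X$ into short circuits and to bring these to prepared places. We then build closed walks that can take in circuits at these places, and can pass vertices among themselves until each is a Hamilton cycle.

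Choose constants $\mu,1/b,\theta,\lambda_2,\lambda_1,\rho$ in this order, each small in terms of $k$ and those before it. Put $\Delta_i=\lambda_inp$ and $M=\lfloor\theta n^{k-1}p\rfloor$. Implied constants depend only on $k$, unless a subscript says otherwise.

\subsection{Networks}

A \emph{circuit} with ends $a,a'$, which are disjoint tuples, is a path from $a$ to $a'$ together with a path from $a'$ to $a$. The two paths may share further vertices.

Let $\Delta\in\{\Delta_1,\Delta_2\}$. Form a graph $\Gamma$ on the tuples by joining each disjoint pair with probability $\Delta/n^{k-1}$. Then \qs\ all degrees are $\Delta\pm\sqrt\Delta\log n$, and no vertex lies in more than $\log^2n$ neighbours of a tuple. By Fact \ref{matrix}, all nontrivial eigenvalues of the random walk on $\Gamma$ have absolute value $O(\log n/\sqrt\Delta)\le n^{-1/4}$. So after $t=4k$ steps from any tuple, the walk is at any given tuple with probability $(1+o(1))n^{1-k}$.

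For each edge $xy$ of $\Gamma$, request connectors from $x$ to $y$ and from $y$ to $x$, with colours $x,y$ and with $W=V$. Lemma \ref{embed} provides them. We call the resulting circuit a \emph{link}, and identify it with the edge $xy$. The union of the links is the \emph{network} $\cN_1$ or $\cN_2$, according to the value of $\Delta$. Each tuple occurs on $O(\Delta)$ links, so each vertex lies in $O(\Delta n^{k-2})$ links. The links at $x$ have disjoint interiors, so a vertex outside $x$ lies in at most $\log^2n+1$ of them.

For $v\notin x$, let $\psi_x(v)$ be the probability that a random walk of $2t$ steps from $x$ uses a link containing $v$. For $v\in x$ put $\psi_x(v)=0$. The preceding remarks give
\begin{equation}\label{psi}
\psi_x(v)\le n^{-1/2},\qquad\sum_v\psi_x(v)=O(1),\qquad\sum_x\psi_x(v)=O(n^{k-2}).
\end{equation}

A \emph{route} is a walk in $\Gamma$ whose links are vertex-disjoint, except that consecutive links share their common end. Its links form a path of $G$ in each direction between its ends. Its \emph{inner} vertices are those outside its two ends. A \emph{bridge} between disjoint tuples $a,a'$ is a random walk of $3t$ steps from $a$, conditioned to end at $a'$. If any of its three thirds is omitted, the law of the rest is at most twice that of independent unconditioned walks from $a$ and $a'$. This gives the following properties.
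\begin{itemize}
\item[(B1)] A bridge contains a given $v\notin a\cup a'$ with probability $O(\psi_a(v)+\psi_{a'}(v))$.
\item[(B2)] A bridge is a route with probability $1-o(1)$. Indeed, any two of its links avoid one of the thirds. With probability $1-o(1)$, an unconditioned walk is a route and independent walks from $a$ and $a'$ are vertex-disjoint.
\item[(B3)] A bridge uses a given link with probability $O(1/\Delta)$. If each tuple is an end of at most $m$ bridges in expectation, then each link is used $O(m/\Delta)$ times in expectation.
\end{itemize}

From now on $X$ denotes any balanced oriented $k$-graph that has out-degrees at most $\rho np$ and is edge-disjoint from the networks.

\begin{claim}\label{c1}
$X\cup\cN_1$ decomposes into circuits with $O(1)$ vertices each.
\end{claim}

\begin{proof}
Split $X$ into closed trails in the digraph on tuples. Cut each trail into an even number $2m$ of segments, each of one or two arcs. These segments are paths. Say that segment $i\in\mathbb Z_{2m}$ runs from $x_{i-1}$ to $x_i$. Greedily choose tuples $w_i=w_{-i}$ so that $w_{i-1}$, $w_i$ and segment $i$ are pairwise disjoint, and so that each tuple is chosen $O(\rho np)$ times over all trails.

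The task for $i$ is to take a bridge in $\cN_1$ from $x_i$ to $w_i$. We condition it to be a route whose inner vertices avoid $w_{i-1}$, $w_{i+1}$ and segments $i$, $i+1$. This event has probability $1-o(1)$. The tokens are its links and the pairs $(v,\text{segment }i)$ and $(v,\text{segment }i+1)$ for inner vertices $v$. By (B1) and (B3) the loads are $O(\rho/\lambda_1)$, so Lemma \ref{select} applies.

Let $S_i$ be the path that follows a route from $w_{i-1}$ to $x_{i-1}$, then segment $i$, then a route from $x_i$ to $w_i$. These paths use each chosen route once in each direction. Also $S_i$ and $S_{1-i}$ form a circuit with ends $w_{i-1},w_i$. The unused links are circuits as well.
\end{proof}

The degrees of $X\cup\cN_1$ are $O(\Delta_1)$. So each tuple is an end of $O(\Delta_1)$ of these circuits, and each vertex lies in $O(\Delta_1n^{k-2})$ of them.

\subsection{Docks}

A \emph{dock} is a triple $(x,y,h)$ of disjoint tuples. A \emph{block} $\cB$ is a set of vertex-disjoint docks, and $V(\cB)$ is the set of their vertices. A \emph{docking} of a family of circuits assigns to each circuit its own dock $(x,y,h)$ in some block, subject to two conditions. First, the circuit has ends $x,y$ and avoids $h$. Second, the docks of each block remain vertex-disjoint when their circuits are added to them.

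\begin{claim}\label{c2}
There are $2M$ blocks, with each tuple in $O(\theta np)$ docks, such that for every $X$ the union $X\cup\cN_1\cup\cN_2$ decomposes into circuits that have $O(1)$ vertices each and admit a docking.
\end{claim}

\begin{proof}
Give each link $xy$ of $\cN_2$ a private dock $(x,y,h)$, where $h$ avoids the link and each tuple serves as $h$ only $O(\Delta_2)$ times. Each set consisting of a link and its dock meets $O(\Delta_2n^{k-2})<M$ others. So we can greedily put the private docks into $M$ blocks, with these sets disjoint in each block.

The other $M$ blocks are called \emph{free}. Each has $\lfloor\mu n\rfloor$ docks. We choose these by Lemma \ref{select}, with uniformly random docks as outcomes and pairs (vertex, block) as tokens. Use \eqref{psi}, scaling $\psi$ by $\Theta(n^{1/2})$ in the test functions. We obtain:
\begin{itemize}
\item[(D1)] each tuple is in $O(\mu M/n^{k-2})$ free docks;
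\item[(D2)] each vertex is in $V(\cB)$ for $O(\mu M)$ free blocks $\cB$;
\item[(D3)] for each free $\cB$ and each $v$, the sum of $\psi_x(v)$ over the tuples $x$ of $\cB$ is $O(\mu)$;
\item[(D4)] for each free $\cB$ and each tuple $a$, we have $\sum_{v\in V(\cB)}\psi_a(v)=O(\mu)$.
\end{itemize}

Given $X$, make each circuit $Q$ from Claim \ref{c1} a task. Let its ends be $a,a'$. Choose a uniformly random free dock $(x,y,h)$, say in block $\cB$, and bridges in $\cN_2$ from $a$ to $x$ and from $a'$ to $y$. Condition on the event that $Q$ avoids $V(\cB)$, both bridges are routes, and their inner vertices avoid $Q$, $V(\cB)$ and each other. By (B1), (B2), (D2) and (D4), this event has probability $1-O(\mu)$.

The tokens are the dock, the links, and the pairs $(v,\cB)$ where $v$ is in $Q$ or is an inner vertex of a route. There are $O(\Delta_1n^{k-1})$ tasks, so a dock has load $O(\lambda_1/(\mu\theta))$. By (D1) and (B3), a link has load $O(\lambda_1/\lambda_2)$. By (B1), \eqref{psi} and (D3), the load of $(v,\cB)$ is
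\[O\Big(\frac{\Delta_1n^{k-2}}M+\frac{\Delta_1}M\sum_a\psi_a(v)+\frac{\Delta_1n^{k-1}}{\mu nM}\cdot\mu\Big)=O(\lambda_1/\theta).\]
So Lemma \ref{select} applies. Each $Q$ and its two routes form a circuit with ends $x,y$, which we assign to the chosen dock. The unused links of $\cN_2$ go to their private docks.
\end{proof}

\subsection{Building the cycles}

Let $\Lambda=O(1)$ bound the number of vertices in a dock together with its circuit. Partition $V$ at random into $b$ parts. A \emph{region} is a union of $\Lambda$ parts. For each block and each region, create two \emph{active} colours. Let $m\ge M$ be the number of active colours. For each region, also create $4m$ \emph{spare} colours. Write $R_c$ for the region of colour $c$, and $r_0=O_b(M)$ for the number of colours. Each colour will become a Hamilton cycle. A \emph{cell} is a pair $(v,c)$ of a vertex and a colour.

With $\beta$ from Lemma \ref{close}, fix disjoint sets $Y_1,\dots,Y_4$, each a union of $\lfloor\beta b/5\rfloor$ parts. We apply Lemma \ref{embed} in four rounds. For a request in round $i$, the set $W$ is $Y_i$ minus the regions of the colours of the request. Thus $|W|\ge\beta n/6$.

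\medskip\noindent\textbf{Round 1.}
Let $c,c'$ be the active colours of a block and a region. For each dock $(x,y,h)$ of the block that lies inside the region, request connectors $P$ from $x$ to $h$ and $P'$ from $y$ to $h$, both with colours $c,c'$. Give $c$ the piece $(x,h)$ and give $c'$ the piece $(y,h)$.

Call a cell $(v,c)$ \emph{exposed} if $c$ is active, $v\in R_c$, and $v$ is in none of these pieces of $c$. Let $t_v$ be $s$ plus the number of arcs of $\cN_1\cup\cN_2$ with last entry $v$. Then $t_v\le m$, and there are at most $m$ exposed cells at $v$.

For each $v$ take a copy of the graph in Fact \ref{template}. Keep $m+t_v$ vertices of $Z$ and delete the rest of $Z$. Identify the $3m+t_v$ remaining vertices of $Y\cup Z$ with distinct cells $(v,c)$ having $v\in R_c$. Do this so that all exposed cells at $v$ lie in $Z$ and all other cells used have spare colours. These are the \emph{template cells} at $v$, and the $3m$ vertices of $I$ are the \emph{carriers} of $v$. If any $t_v$ exposed cells at $v$ are removed, the carriers can be perfectly matched to the remaining template cells.

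\medskip\noindent\textbf{Rounds 2 and 3.}
Let a carrier of $v$ be adjacent to the cells $(v,c_1),\dots,(v,c_d)$, where $d\le100$. In round 2 request a slot for $v$, and keep only its long path, say from $g$ to $g'$. In round 3 request $d-1$ connectors from $g$ to $g'$. All these requests have colours $c_1,\dots,c_d$. Give each $c_i$ the piece $(g,g')$. By handing one of the $d$ paths to each colour, the carrier can deliver $v$ to any one of its colours.

\medskip\noindent\textbf{Round 4.}
Let $u$ be an interior vertex of a connector from round 1 or 3, with colours $c_1,\dots,c_d$. For each $i<d$ request a slot for $u$ with colours $c_i,c_{i+1}$, and give its ends to both colours as a piece. If the connector is handed to $c_j$, we hand the long path of slot $i$ to $c_i$ when $i<j$, and to $c_{i+1}$ when $i\ge j$. The other colour of the slot gets the short path. Then each of $c_1,\dots,c_d$ receives $u$ exactly once, whatever $j$ is.

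\medskip
In each round a colour belongs to $O(n/b)$ requests, and a vertex is prescribed $O_b(M)$ times. A tuple is prescribed $O_b(\theta np)$ times, by Claim \ref{c2} and the last assertion of Lemma \ref{embed}. So that lemma applies in each round, and each tuple is in $O_b(\theta np)$ pieces.

Let $U_c$ consist of the vertices of the pieces of $c$, the interior vertices of the connectors having colour $c$, and the vertices $v$ for which $(v,c)$ is a template cell. These three sets are disjoint, and $U_c\subseteq R_c\cup Y_1\cup\dots\cup Y_4$. By Lemma \ref{close}, join the pieces of each colour $c$ by paths whose interiors partition $V\setminus U_c$. Let $A$ consist of these paths, the paths kept in the four rounds, and $\cN_1\cup\cN_2$.

Hand each $P$ to $c$ and each $P'$ to $c'$, hand out the carriers' paths in any way, and follow the rule of round 4. This partitions $A\setminus(\cN_1\cup\cN_2)$ into $r_0$ closed walks. The walk of colour $c$ visits $v$ exactly once if $(v,c)$ is not a template cell. The $3m+t_v$ template cells at $v$ receive $3m$ visits in total. Hence $A$ is balanced, and $v$ is the last entry of $(r_0-t_v)+(t_v-s)=r_0-s$ of its arcs.

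Finally let $X$ be as in Lemma \ref{absorb}, and take the docking from Claim \ref{c2}. Consider a circuit at the dock $(x,y,h)$, with paths $S$ from $x$ to $y$ and $S'$ from $y$ to $x$. Choose a region containing the circuit and the dock, and let $c,c'$ be the active colours of this block and region. In place of $P$ and $P'$, hand $SP'$ to $c$ and $S'P$ to $c'$. Each arc of $S$ or $S'$ then covers one exposed cell, at its last entry, and by the definition of a docking these cells are all distinct. As $X$ is $s$-balanced, exactly $t_v$ exposed cells at $v$ are covered in this way. Let the carriers deliver $v$ to the other template cells along a perfect matching, and follow the rule of round 4. Now $A\cup X$ is partitioned into $r_0$ closed walks, each visiting every vertex exactly once. \qed

\section{Proof of Lemma \ref{approx}}\label{s:approx}

Choose $\zeta$ small in terms of $k,\gamma,K$, and then an integer $L$ large in terms of $\zeta$. Let $J=\lceil\log^2n\rceil$. Choose independent random sets $Z_1,\dots,Z_J$, called \emph{zones}, each containing each vertex with probability $\zeta$. Then \qs\ every $k$-set lies in $(1+o(1))\zeta^kJ$ zones, and every $L$-set avoids $(1+o(1))(1-\zeta)^LJ$ zones. Distribute $r$ colours evenly among the zones, and write $Z(c)$ for the zone of colour $c$.

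Keep a random half of $G$ for the end of the proof. Give each arc of the other half to a random zone containing it. The arcs given to $Z_j$ are \qs\ $p/(2\zeta^kJ)$-good on the vertex set $Z_j$. By Lemma \ref{flex} they contain at least $\theta_0n^{k-1}p/(3\zeta J)\ge\lceil r/J\rceil$ paths that are flexible with respect to random sets $W_1,W_2\subseteq Z_j$. Give each colour one flexible path in its zone.

We next cover most vertices outside the zones. For a path $P$ on $L$ vertices in $D$, let $w(P)$ be the product of $1/d^+(x)$ over all its tuples $x$ except the first and the last. Suppose one arc of $P$ and its position are prescribed. As $d^+=(1+o(1))d^-$, the weight $w(P)$ is $1+o(1)$ times the probability of obtaining $P$ by walking at random forwards and backwards from that arc. Each step hits a given vertex with probability $O(1/(np))$. Also, each vertex occurs in each position of $(1+o(1))r$ arcs. It follows that the paths through a given arc have total weight $(1+o(1))(L-k+1)$, and those through a given vertex have total weight $(1+o(1))Lr$. The total is $O(1/(np))$ for two given arcs. It is $O(r/(np))$ for two given vertices, since some arc of $P$ contains exactly one of them.

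By McDiarmid's inequality, \qs, for all $j$ and all $v\notin Z_j$ the paths through $v$ that avoid $Z_j$ have total weight $(1+o(1))(1-\zeta)^{L-1}Lr$. Here the squared Lipschitz constants sum to $O(r^2/(np))$.

Form an auxiliary hypergraph whose vertices are the arcs of $D$ and the pairs $(v,c)$ with $v\notin Z(c)$. For each colour $c$ and each $P$ avoiding $Z(c)$, it has an edge consisting of the arcs of $P$ and the pairs $(v,c)$ with $v\in P$. Give this edge the weight
\[\frac{w(P)}{(1-\zeta)^{L-1}Lr}.\]
The total weight is $1+o(1)$ at each pair $(v,c)$, and $(1+o(1))(1-\zeta)(L-k+1)/L$ at each arc. It is $O(1/(np))$ at any two auxiliary vertices. After scaling by $1-o(1)$, apply Fact \ref{nibble}. As edge sets we take those with a given colour, those whose path contains a given vertex, those whose path has an arc leaving a given tuple, and those whose path has a given end.

We obtain edge-disjoint coloured paths. Those of colour $c$ are vertex-disjoint and cover all but $o(n)$ vertices of $V\setminus Z(c)$, and we declare the remaining ones loose. Each vertex is loose $o(r)$ times. Each tuple is an end of at most $3Knp/L$ paths. At most $(\zeta+k/L)Knp\le\gamma np$ of the arcs leaving any tuple are unused.

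Apply Lemma \ref{join} to the half of $G$ that we kept, with $\omega=\eta\zeta/2$. The pieces of a colour are its paths in $D$ and its flexible path. The flexible path then covers the unused vertices of the zone, and each colour becomes a Hamilton cycle. \qed

\section{Finishing the proofs of Theorems \ref{main} and \ref{tight}}\label{finish}

\subsection{Proof of Theorem \ref{tight}}

Let $\gamma$ be small in terms of $k$ and $K$. Orient $H$ at random, and put the edges independently into classes $1,2,3,4$ with probabilities $1/4$, $1/4$, $\gamma$, $1/2-\gamma$. By Lemma \ref{orient}, reordering some edges of class 1 gives an $r$-balanced orientation.

The arcs of $H_0$ in class 2 are \qs\ $p/(4k!)$-good. Apply Lemma \ref{absorb} to them with $s=\lceil\gamma r\rceil$, obtaining $A$ and $r_0$. Let $D$ consist of the arcs that are neither in $A$ nor in class 3. It contains class 4, so its degrees are $\Theta(np)$. In class 3, \qs, in- and out-degrees differ by $o(np)$ and each vertex is the last entry of $(1+o(1))\gamma r$ arcs. So $D$ satisfies the hypotheses of Lemma \ref{approx} with $r-r_0$ in place of $r$. For $G$ we take the arcs of $H_0$ in class 3, which are $\gamma p/k!$-good.

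We obtain $r-r_0$ edge-disjoint Hamilton cycles. The arcs outside these cycles and $A$ form an $s$-balanced $X$ with out-degrees at most $\gamma(K+1)np\le\rho np/(4k!)$. So $A\cup X$ decomposes into $r_0$ further Hamilton cycles. \qed

\subsection{Proof of Theorem \ref{main}(a)}

We take $\e_0$ small in terms of $k$ and of the constant in Theorem \ref{tight}. Sorting the edges of a tight Hamilton cycle by their starting position modulo $\ell$ splits it into $\ell$ cycles of type $\ell$, which we call its \emph{phases}.

Write $|H|=rn+j$ with $0\le j<n$. Lemma \ref{close}, applied to a random orientation, gives a tight Hamilton cycle. Delete $j$ of its edges, including $\lfloor\ell j/n\rfloor$ whole phases. The remaining $k$-graph, which we again call $H$, is $(2\e_0,p)$-typical, and it suffices to decompose it.

Suppose first that $\ell\mid k$, so that $H$ was vertex-regular. Let $g=\gcd(n,k)$. Then $\ell\mid g$, and $n/g$ divides $j$ because $n\mid kj$. We may therefore take the deleted edges to be a union of phases of type $g$, each of which is vertex-regular. Theorem \ref{tight} then finishes the proof.

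Now suppose that $\ell\nmid k$. The degrees are $(1\pm O(\e_0))kr$, and we shall equalize them. A \emph{$(u,v)$-shift} is a sequence $uvf_1\dots f_{k-1}$ of distinct vertices such that
\[\{u,v,f_1,\dots,f_{k-2}\}\quad\text{and}\quad\{u,f_1,\dots,f_{k-1}\}\]
are edges. Split $H$ at random into three parts of equal density. Pair the units of degree surplus over $kr$ with the units of deficit. For a pair with surplus at $a$ and deficit at $a'$, the task is to choose a random vertex $w$, an $(a,w)$-shift and a $(w,a')$-shift. The shifts lie in the first part and share only $w$, and we choose their vertices uniformly one at a time. The tokens are the four edges.

A given shift through $a$ or $a'$ is chosen with probability $O(n^{-k}p^{-2})$. An edge lies in $O(np)$ shifts, and each vertex serves as $a$ or $a'$ in $O(\e_0r)$ tasks. So the loads are $O(\e_0)$. Lemma \ref{select} gives edge-disjoint shifts such that each $(k-1)$-set lies in $O(\e_0np)$ of their edges. In particular each vertex lies in $O(\e_0r)$ shifts.

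Partition $V$ at random into $b=\lceil(k+1)/\beta\rceil$ parts. Greedily colour the shifts with $r_0=O(\e_0r)$ colours, so that the shifts of each colour are disjoint and together meet at most $k+1$ parts. Regard the first and last tuples of each shift as a piece, and let $U_c$ be the set of vertices in shifts of colour $c$. Apply Lemma \ref{close} to a random orientation of the second part of $H$. Each colour gives a cyclic order of $V$. Its intervals of length $k$ are edges that we have set aside, except for the interval $vf_1\dots f_{k-1}$ of each shift.

Split each order into its $\ell$ phases. For each shift, interchange $u$ and $v$ in the phase containing the exceptional interval. The only intervals affected by this interchange are the one starting at $v$ and the one ending at $u$. Their starting positions differ by $k$, so the latter is not in this phase. Thus the only effect is to replace $\{v,f_1,\dots,f_{k-1}\}$ by the edge $\{u,f_1,\dots,f_{k-1}\}$, which moves one unit of degree from $v$ to $u$.

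We obtain $\ell r_0$ edge-disjoint type $\ell$ cycles in $H$, and after their removal every degree is $k(r-r_0)$. The third part of $H$ is untouched and is $(3\e_0,p/3)$-typical. So Theorem \ref{tight} decomposes the rest. \qed

\subsection{Proof of Theorem \ref{main}(b)}\label{partb}

For $u\ne v$ let $F(u,v)$ be the family of $(k-1)$-sets $f$ with $u,v\in N(f)$. Then $|F(u,v)|=\Theta(n^{k-1}p^2)$. Write $d(v)$ for the degree of $v$, and define
\[w_0(e)=1+\sum_{u\in e}\ \sum_{v\in N(e\setminus\{u\})\setminus\{u\}}\frac{d(v)-d(u)}{n|F(u,v)|}=1\pm O(\e).\]
The terms belonging to a pair $u,v$ transfer weight $(d(v)-d(u))/n$ from $v$ to $u$, and do not affect other vertices. So $w_0$ has total weight $k|H|/n$ at every vertex.

We next show how to round such a weighting. Let $\gamma>0$ be constant, and let $w:H\to[\gamma,1-n^{-1/3}]$ have total weight $kr$ at every vertex, with $r$ an integer. Give each edge $e$ an independent uniform label in $[0,1]$. Let $H'$ consist of the edges with label at most $w(e)$, and $H_0$ of those with label at most $\gamma/2$. Condition on $|H'|=rn$. This has probability at least $1/(|H|+1)$, since an integer mean of a sum of independent indicators is a mode. So the following still hold \qs. The $k$-graph $H_0$ is $(2\e_0,\gamma p/2)$-typical. The degrees in $H'$ are $kr\pm\sqrt r\log n$. For all $u\ne v$ there are $\Omega(n^{k-4/3}p^2)$ sets $f$ with $f\cup\{u\}\in H'\setminus H_0$ and $f\cup\{v\}\in H\setminus H'$.

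Pair the units of surplus in $H'$ with the units of deficit. For each pair $u,v$ choose a random such $f$, and replace $f\cup\{u\}$ by $f\cup\{v\}$. With edges as tokens, the loads are $O(\sqrt r\log n/(n^{k-4/3}p^2))=o(1)$. By Lemma \ref{select} we can make every degree $kr$, keeping $H_0$ and changing only $o(np)$ edges at each $(k-1)$-set. Theorem \ref{tight}, with $K=O(1/\gamma)$, now gives $\nu_\ell(H)\ge\ell r$.

Taking $w$ to be $w_0$ times a suitable factor $1-O(\e+n^{-1/3})$ proves the bound on the number of edges missed. For the other assertion, let $H^*$ be a vertex-regular spanning subgraph of degree $\reg(H)$. Take $w=(1-4\gamma)\mathbf 1_{H^*}+2\gamma w_0$, scaled by $1-o(1)$ so that the weight at a vertex is a multiple of $k$. This gives $\nu_\ell(H)\ge(1-5\gamma)\ell\reg(H)/k$ for every small fixed $\gamma$. \qed

\subsection{Two examples}\label{limits}

Let $\ell\mid k$ and fix $\e,p$. Take a random $k$-graph in which the edges through one vertex have probability $(1-c\e)p$ and all others have probability $p$. For small $c=c(k)>0$ it is \qs\ $(\e,p)$-typical, and also $(\e,p)$-regular. Because of the special vertex, every packing misses an $\Omega(\e)$-fraction of the edges. So the dependence on $\e$ in Theorem \ref{main}(b) is best possible.

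Next let $k=3$. Divisibility obstructions to tight cycle decompositions of 3-graphs were found in \cite{PS,FL}, and we give one that satisfies Definition \ref{typ} for $s\le2$. Choose $\phi(a,b)=-\phi(b,a)\in\mathbb Z_3$ uniformly at random for each pair. Let $H$ consist of the triples with $\phi(a,b)+\phi(b,c)+\phi(c,a)=0$. Then \qs\ $H$ satisfies the cases $s\le2$ with $p=1/3$ and $\e=o(1)$. For an edge $abc$, the value $\chi(abc)=\phi(b,c)-\phi(a,b)$ does not depend on the order of its vertices. The sum of $\chi$ over any tight cycle is zero.

The rounding in Section \ref{partb} used the case $s=3$ only to make $H_0$ typical. Apply it with $w=(1/2+o(1))w_0$. We obtain a vertex-regular $H'\subseteq H$, with degree divisible by 3, that satisfies the cases $s\le2$ with $p=1/6$ and $\e=o(1)$. If $\chi$ sums to zero on $H'$, pick distinct $u,v,b,b'$ with $\phi(b,v)-\phi(b,u)\ne\phi(b',v)-\phi(b',u)$. Replace two edges $abu,a'b'v\in H'$ by $abv,a'b'u\in H\setminus H'$. Suitable $a,a'$ exist, since the random sample has linearly many of each and the rounding spoils only $o(n)$. This preserves the degrees and makes the sum of $\chi$ nonzero. So $H'$ has no decomposition into tight cycles, and the case $s=3$ cannot be dropped from Definition \ref{typ}.

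\end{document}
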